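\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{On the residual spectrum with arbitrary cuspidal support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula for the multiplicity of the Langlands quotients attached to a cuspidal datum in the part of the residual spectrum supported by that datum. It holds for every connected reductive group over a number field and every cuspidal datum. Apart from the action of a finite group, it involves only the orders of the rank one normalizing factors at one point. In particular, it describes the whole everywhere unramified residual spectrum of a split group, which in general had been treated only for cuspidal support on a torus. We deduce the existence of residual representations predicted by Arthur's conjectures, among them lifts of modular forms to $E_8$ and $F_4$.
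\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a number field $F$ with ring of adeles $\A$. Fix a minimal Levi subgroup and a maximal compact subgroup $K$ of $G(\A)$ in good position. Automorphic forms will be $K$-finite functions on $G(F)A_G\backslash G(\A)$, where $A_G$ is the identity component of the group of real points of the maximal $\mathbb Q$-split central torus of $\mathrm{Res}_{F/\mathbb Q}G$. Representations are identified with their spaces of $K$-finite vectors, and $i_Q^G$ is normalized induction.

Let $M$ be a proper semi-standard Levi subgroup. Write $\mf a^*$ for the real vector space spanned by the roots of the split center of $M$, and $\mf a$ for its dual. We fix a Weyl invariant scalar product on $\mf a^*$ and put $\langle\lambda,\alpha^\vee\rangle=2(\lambda,\alpha)/(\alpha,\alpha)$. Let $\mc P$ be the set of parabolic subgroups with Levi factor $M$. For $Q=MU_Q\in\mc P$, let $\Sigma(Q)$ be the set of reduced roots in $U_Q$, let $C_Q\subset\mf a^*$ be the closed positive chamber, and let $\ol Q$ be the opposite parabolic subgroup.

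Let $\sigma$ be an irreducible unitary cuspidal automorphic representation of $M(\A)$, trivial on $A_G$, and denote by $\sigma_\lambda$ its twist by $\lambda\in\mf a^*_\C$. Fix $\nu\in\mf a^*$ and $P\in\mc P$ with $\nu\in C_P$. Let $\mc A(\sigma,\nu)$ be the space of automorphic forms whose cuspidal support is the conjugacy class of $(M,\sigma_\nu)$, and $\mc A^2(\sigma,\nu)$ its subspace of square integrable forms. The residual spectrum of $G$ is the direct sum of the spaces $\mc A^2(\sigma,\nu)$ over the conjugacy classes of triples $(M,\sigma,\nu)$.

At a place $v$, write $\sigma_v$ as the Langlands quotient of $i_{R_v}^M\tau_{v,\mu_v}$. Here $R_v$ is a parabolic $F_v$-subgroup of $M$ with Levi factor $M'_v$, the representation $\tau_v$ is tempered, and $\mu_v$ is real. Choose a parabolic subgroup $B_v$ of $G$ with Levi factor $M'_v$ whose closed chamber contains $\mu_v+\nu$. Then $i_{B_v}^G\tau_{v,\mu_v+\nu}$ is a finite direct sum of standard modules. We call an irreducible admissible representation $\pi=\otimes_v\pi_v$ a \emph{Langlands constituent} of $\sigma_\nu$ if every $\pi_v$ is the Langlands quotient of one of these standard modules. If $\sigma$ is tempered and $\nu$ is regular, there is just one Langlands constituent, the irreducible quotient of $i_P^G\sigma_\nu$.

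Denote by $W$ the stabilizer of $\sigma_\nu$ in $W(M)=N_G(M)(F)/M(F)$, and by $\mc A_Q(\sigma_\lambda)$ the space of automorphic forms on $U_Q(\A)M(F)\backslash G(\A)$ induced from the $\sigma_\lambda$-isotypic cusp forms. The standard intertwining operators attached to the elements of $W$ are holomorphic at $\nu$, and they define an action of $W$ on $\mc A_P(\sigma_\nu)$. Let $Y(\pi)$ be the representation of $W$ which contains each irreducible $\vartheta$ as often as $\pi$ is a composition factor of $\Hom_W(\vartheta,\mc A_P(\sigma_\nu))$.

The standard operator $J_{Q|P}(\lambda):\mc A_P(\sigma_\lambda)\to\mc A_Q(\sigma_\lambda)$ is the product of normalized local operators with a scalar $\prod_{\alpha\in\Sigma(P)\setminus\Sigma(Q)}c_\alpha(\lambda)$, where $c_\alpha$ is a meromorphic function of $\langle\lambda,\alpha^\vee\rangle$ (see section 2). For $\alpha\in\Sigma(P)$, let $n_\alpha\in\mathbb Z$ be the order of the pole of $c_\alpha$ at $\langle\nu,\alpha^\vee\rangle$, zeros being counted negatively. We shall see that $n_\alpha$ does not depend on the normalization, vanishes if $\langle\nu,\alpha^\vee\rangle=0$, and is $W$-invariant on the remaining roots. Let $\mc S$ be the ring of polynomial functions on $\mf a_\C^*$, and put
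$$x_\alpha(\lambda)=\langle\lambda-\nu,\alpha^\vee\rangle,\qquad f_Q=\prod_{\alpha\in\Sigma(P)\setminus\Sigma(Q)}x_\alpha^{-n_\alpha}.$$
Finally, let $\mc P'$ be the set of $Q\in\mc P$ such that $(\nu,y)\ge0$ for some nonzero $y\in C_Q$. The quotient of fractional ideals
$$\mc R(\sigma,\nu)=\sum_{Q\in\mc P}\mc Sf_Q\Big/\sum_{Q\in\mc P'}\mc Sf_Q$$
is a graded representation of $W$. Our main result is the following formula.

\begin{thm}\label{main}
The multiplicity of a Langlands constituent $\pi$ of $\sigma_\nu$ in $\mc A^2(\sigma,\nu)$ is
$$\dim\Hom_W\bigl(Y(\pi),\mc R(\sigma,\nu)\bigr).$$
\end{thm}

Nothing is assumed about the ramification, genericity or temperedness of $\sigma$, nor about the zeros and poles of its $L$-functions.

Langlands \cite{L} showed that the residual spectrum is spanned by iterated residues of Eisenstein series. Which of these residues survive has since been decided in a number of cases. The answer is complete for $GL_n$ \cite{MW1}, and there are extensive results for classical groups (\cite{Mo1}, \cite{Mo2}, \cite{JLZ}) and for groups of small rank such as $G_2$ (\cite{K}, \cite{Z}). For a general split group, the spherical spectrum supported on unramified characters of a maximal torus was determined by De Martino, Heiermann and Opdam (\cite{DHO1}, \cite{DHO2}) and, for the trivial character and by a geometric method, by Kazhdan and Okounkov \cite{KO1}. Direct constructions of forms in this part of the spectrum are due to Miller \cite{Mi} and Hegde \cite{He2}. For general cuspidal support, a geometric approach to the unramified case is outlined in \cite{KO2}, and Hegde \cite{He1} has proposed that the points which carry residual spectrum should be visible on a scalar rational function. As far as we know, no multiplicity formula had been proved in this generality.

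If $G$ is split, denote by $r_\gamma$ the representation of the dual group $\wh M$ on the space of a nonzero weight $\gamma\in\mf a$ of $Z(\wh M)^\circ$ in $\wh{\mf g}$. The Gindikin--Karpelevich formula gives the following special case.

\begin{cor}\label{sph}
Let $G$ be split, $K$ standard and $\sigma$ everywhere unramified. Then
$$\dim\mc A^2(\sigma,\nu)^K=\dim\Hom_W\bigl(\mc A_P(\sigma_\nu)^K,\mc R(\sigma,\nu)\bigr),$$
and $n_\alpha$ is the order of the pole along $x_\alpha=0$ of the quotient of completed $L$-functions
$$\prod_{\gamma\in\mathbb R_{>0}\alpha^\vee}\frac{L(\langle\lambda,\gamma\rangle,\sigma,r_\gamma)}{L(1+\langle\lambda,\gamma\rangle,\sigma,r_\gamma)}.$$
\end{cor}

The formula can be evaluated in the setting of Arthur's conjectures \cite{A3}. Let $G$ be split and semisimple, and let $\sigma$ be globally generic and everywhere tempered. Write $L^S$ for partial $L$-functions. We call a reductive subgroup $\mc L$ of $\wh M$, with connected centralizer $H$ in $\wh G$, a \emph{parameter} for $\sigma$ if
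\begin{enumerate}
\item[(P1)] $Z(\wh M)^\circ$ is a maximal torus of $H$;
\item[(P2)] $-\operatorname{ord}_{s=1}L^S(s,\sigma,r_\gamma)=\dim r_\gamma^{\mc L}$ for every $\gamma$;
\item[(P3)] the Weyl group of $H$, viewed as a subgroup of $W(M)$, fixes $\sigma$.
\end{enumerate}
These are the properties expected of the image of the Langlands parameter of $\sigma$. We say that $\nu$ is \emph{distinguished} for $H$ if $H$ is semisimple and $2\nu$ is the neutral element of an $\mf{sl}_2$-triple in $\mf h=\mathrm{Lie}(H)$ whose centralizer in $\mf h$ is zero. Let $\pi(\sigma,\nu)$ be the Langlands constituent with generic tempered data, defined in section 5.

\begin{thm}\label{gen}
In this situation, assume that $\sigma$ has a parameter and that $L^S(s,\sigma,r_\gamma)$ is finite and nonzero at $s=\langle\nu,\gamma\rangle$ whenever $0<\langle\nu,\gamma\rangle<1$.

(i) If $\nu$ is distinguished for $H$, then $\pi(\sigma,\nu)$ occurs in $\mc A^2(\sigma,\nu)$.

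(ii) If $\sigma$ has multiplicity one in the cuspidal spectrum of $M$, then the multiplicity of $\pi(\sigma,\nu)$ in $\mc A^2(\sigma,\nu)$ is $1$ if $\nu$ is distinguished for $H$, and $0$ otherwise.
\end{thm}

For distinguished $\nu$, the assumption concerns only values at $s=1/2$, and it is often empty. When a central value vanishes, theorem \ref{main} still applies, and the representation may remain residual (proposition \ref{F4}).

Two limits of these results should be noted. The integers $n_\alpha$ are the input of theorem \ref{main}; their determination is a problem in relative rank one which we do not solve. Also, ramified residual representations need not be Langlands constituents. The remaining ones are described by proposition \ref{lattice}, but that description involves the local intertwining operators.

In section 2 we show that the normalized intertwining operators become invertible after projection to a Langlands constituent. The factorization used there is the one behind Zhang's non-vanishing lemma \cite{Zh}. In section 3, Franke's theorem takes the place of the contour shifts and leads to theorem \ref{main}. In section 4 we compute the relevant part of $\mc R(\sigma,\nu)$ when the poles come from a root system, by the method of Ellingsrud and Str\o mme \cite{ES}; equivariant cohomology was brought to this subject in \cite{KO1}. Retaining from a cuspidal representation only its rank one zeros and poles, and then working in the root system they define, is a technique of the $p$-adic theory (\cite{H}, \cite{HO}). Section 5 contains the proof of theorem \ref{gen}, and section 6 the applications to modular forms.

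\section{An invertibility property of normalized intertwining operators}

Let $v$ be a place, $M'$ a Levi subgroup of $G$ over $F_v$, and $\tau$ an irreducible tempered representation of $M'(F_v)$. Let $B$ and $B'$ be parabolic subgroups with Levi factor $M'$. By \cite[theorem 2.1]{A2}, the standard operator $i_B^G\tau_\xi\to i_{B'}^G\tau_\xi$ can be written as
$$\Bigl(\prod_{\beta\in\Sigma(B)\setminus\Sigma(B')}c_\beta(\tau_\xi)\Bigr)N_{B'|B}(\tau_\xi).$$
Here $c_\beta$ is a meromorphic function of $\langle\xi,\beta^\vee\rangle$ without zeros or poles in the open right half plane. The operators $N_{B'|B}$ satisfy $N_{B''|B}=N_{B''|B'}N_{B'|B}$, are compatible with induction in stages, and are holomorphic and unitary for imaginary $\xi$. For unramified data we take for $c_\beta$ the Gindikin--Karpelevich factors, so that the normalized spherical vectors are preserved. We need two consequences, both for real $\xi$.

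\begin{enumerate}
\item[(N1)] If $\langle\xi,\beta^\vee\rangle\ge0$ for all $\beta\in\Sigma(B)\setminus\Sigma(B')$, then $N_{B'|B}$ is holomorphic at $\xi$.
\item[(N2)] If $\xi$ lies in the closed chamber of $B$, then the image of $N_{\ol B|B}(\tau_\xi)$ is the sum of the Langlands quotients of the standard modules into which $i_B^G\tau_\xi$ decomposes. None of these quotients is a composition factor of the kernel.
\end{enumerate}

The first follows by decomposition into rank one operators. The second is part of the Langlands classification \cite[IV.4 and XI.2]{BW}: the standard modules in question all have the exponent $\xi$, and their other composition factors have strictly smaller Langlands exponents.

For $Q\in\mc P$, put $Q^+=R_vU_Q$ and $Q^-=\ol R_vU_Q$. The representation $i_Q^G\sigma_{v,\lambda}$ is a quotient of $i_{Q^+}^G\tau_{v,\mu_v+\lambda}$. As in \cite{A2}, we normalize the standard operator $i_P^G\sigma_{v,\lambda}\to i_Q^G\sigma_{v,\lambda}$ by the factor belonging to $N_{Q^+|P^+}(\tau_{v,\mu_v+\lambda})$, and call the result $N_{Q|P}(\sigma_{v,\lambda})$. Define $c_\alpha(\lambda)$ as the product of the $c_\beta(\tau_{v,\mu_v+\lambda})$ over all $v$ and all $\beta$ which restrict to a positive multiple of $\alpha$. It converges in a half plane and has a meromorphic continuation. The space $\mc A_Q(\sigma_\lambda)$ is the tensor product of $i_Q^G\sigma_\lambda$ with the multiplicity space of $\sigma$ in the cuspidal spectrum, and one has (cf. \cite[section 6]{A1})
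\begin{equation}\label{norm}
J_{Q|P}(\lambda)=\Bigl(\prod_{\alpha\in\Sigma(P)\setminus\Sigma(Q)}c_\alpha(\lambda)\Bigr)N_{Q|P}(\lambda)\otimes1,\qquad N_{Q|P}(\lambda)=\bigotimes_vN_{Q|P}(\sigma_{v,\lambda}).
\end{equation}
In general $N_{Q|P}(\lambda)$ may have a pole or a kernel at $\nu$.

\begin{lem}\label{factor}
For every $v$ and every $Q\in\mc P$, there are families of intertwining operators
$$i_{B_v}^G\tau_{v,\mu_v+\lambda}\xrightarrow{\ a_Q\ }i_Q^G\sigma_{v,\lambda}\xrightarrow{\ b_Q\ }i_{\ol B_v}^G\tau_{v,\mu_v+\lambda},$$
holomorphic at $\lambda=\nu$, such that $b_Qa_Q=N_{\ol B_v|B_v}$ and $a_Q=N_{Q|P}(\sigma_{v,\lambda})a_P$.
\end{lem}

\begin{proof}
The representation $\sigma_v$ is the image of the operator $N_{\ol R_v|R_v}(\tau_{v,\mu_v})$ of $M$. By induction we obtain a factorization $N_{Q^-|Q^+}=j_Qs_Q$ through $i_Q^G\sigma_{v,\lambda}$, in which $s_Q$ and $j_Q$ are holomorphic in $\lambda$. By definition, $N_{Q|P}s_P=s_QN_{Q^+|P^+}$. Put
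$$a_Q=s_QN_{Q^+|B_v},\qquad b_Q=N_{\ol B_v|Q^-}j_Q.$$
The two identities follow from the multiplicativity of the operators $N$. Both $\Sigma(B_v)\setminus\Sigma(Q^+)$ and $\Sigma(Q^-)\setminus\Sigma(\ol B_v)$ are contained in $\Sigma(B_v)$, so holomorphy follows from (N1).
\end{proof}

For a finite set $\mf F$ of $K$-types, a superscript $\mf F$ will denote the sum of the corresponding isotypic components, and $\mc H$ the corresponding unital subalgebra of the Hecke algebra of $G(\A)$. The functor $X\mapsto X^{\mf F}$ is exact. It takes the irreducible admissible representations that it does not annihilate to pairwise inequivalent simple $\mc H$-modules. Let $\mc O$ be the ring of germs of holomorphic functions at $\nu\in\mf a^*_\C$, and $\mf m$ its maximal ideal.

Fix a Langlands constituent $\pi$ and choose $\mf F$ with $\pi^{\mf F}\ne0$. Put
$$I_Q(\lambda)=(i_Q^G\sigma_\lambda)^{\mf F},\qquad I^+(\lambda)=\Bigl(\bigotimes_vi_{B_v}^G\tau_{v,\mu_v+\lambda}\Bigr)^{\mf F}.$$
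By restriction to $K$, these $\mc H$-modules are realized on finite dimensional spaces $I_Q$ and $I^+$ independent of $\lambda$, and the action is holomorphic in $\lambda$. The composition factors of an induced representation do not depend on the choice of the parabolic subgroup with given Levi factor. Since $i_Q^G\sigma_{v,\nu}$ is a quotient of $i_{Q^+}^G\tau_{v,\mu_v+\nu}$, every simple module therefore occurs in $I_Q(\nu)$ at most as often as in $I^+(\nu)$.

Let $\Omega$ be the set of composition factors of $I^+(\nu)$. It contains $\pi^{\mf F}$. By the density theorem, there is an $\eta\in\mc H$ which acts on $\pi^{\mf F}$ as a projector of rank one, and on the other members of $\Omega$ as zero. In a module with composition factors in $\Omega$, the multiplicity of $\pi^{\mf F}$ is then the dimension of the generalized $1$-eigenspace of $\eta$. For $\lambda$ near $\nu$, the spectral projector
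$$\varepsilon=\frac1{2\pi i}\int_{|z-1|=1/2}(z-\eta)^{-1}dz$$
is defined on $I_Q(\lambda)$ and on $I^+(\lambda)$. It is holomorphic in $\lambda$ and commutes with all intertwining operators.

\begin{prop}\label{invert}
The free $\mc O$-module $\varepsilon(\mc O\otimes I_P)$ is nonzero, and $N_{Q|P}$ maps it isomorphically onto $\varepsilon(\mc O\otimes I_Q)$ for every $Q\in\mc P$.
\end{prop}

\begin{proof}
At almost all places, the operators of lemma \ref{factor} can be chosen to preserve the spherical vectors. Denote their tensor products again by $a_Q$ and $b_Q$. By (N2), $\pi$ is not a composition factor of the kernel of $b_Qa_Q$ at $\lambda=\nu$. Hence $a_Q(\nu)$ is injective on the nonzero space $\varepsilon I^+(\nu)$. As $\dim\varepsilon I_Q(\nu)\le\dim\varepsilon I^+(\nu)$, it maps this space bijectively onto $\varepsilon I_Q(\nu)$. It follows that $a_Q:\varepsilon(\mc O\otimes I^+)\to\varepsilon(\mc O\otimes I_Q)$ is an isomorphism for every $Q$. The relation $a_Q=N_{Q|P}a_P$ gives the result.
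\end{proof}

\section{Reduction to commutative algebra}

Let $\mf F$ be any finite set of $K$-types, and put $V_Q=\mc A_Q(\sigma)^{\mf F}$. For $\phi\in V_Q$, put $\phi_\lambda=e^{\langle\lambda,H_Q(\cdot)\rangle}\phi\in\mc A_Q(\sigma_\lambda)$, where $H_Q$ is the Harish-Chandra map. In this way we view $\mc O\otimes V_Q$ as the $\mc H$-module of germs of holomorphic families $f_\lambda\in\mc A_Q(\sigma_\lambda)^{\mf F}$. Let $\mc K$ be the field of fractions of $\mc O$. In the $\mc K$-vector space $\mc V=\mc K\otimes V_P$ we have the $\mc H$-stable lattices
$$\Lambda_Q=J_{Q|P}^{-1}(\mc O\otimes V_Q),\qquad Q\in\mc P.$$

For $w\in W(M)$, put $(t(w)f)_\lambda(g)=f_{w^{-1}\lambda}(w^{-1}g)$, and write $wQ$ for $wQw^{-1}$. One has $t(w)J_{Q'|Q}=J_{wQ'|wQ}t(w)$ and $J_{Q''|Q}=J_{Q''|Q'}J_{Q'|Q}$. Consequently
$$w\cdot f=J_{P|wP}\,t(w)f\qquad(w\in W)$$
is a semilinear action of $W$ on $\mc V$. It commutes with $\mc H$ and satisfies $w\cdot\Lambda_Q=\Lambda_{wQ}$. If $\nu\in C_Q$, then $J_{Q|P}$ is a product of rank one operators which at $\lambda=\nu$ are evaluated on the unitary axis, where they are holomorphic and invertible \cite[IV.3.12]{MW2}. Thus
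\begin{equation}\label{wall}
\Lambda_Q=\Lambda_P\quad\text{if }\nu\in C_Q.
\end{equation}
In particular $\Lambda_P$ is $W$-stable. The action on $\Lambda_P/\mf m\Lambda_P=\mc A_P(\sigma_\nu)^{\mf F}$ is the one in the introduction.

For $f\in\mc V$, let $E(f)$ be the germ of the meromorphic family of Eisenstein series formed with $f_\lambda$. The functional equation reads $E(w\cdot f)(w\lambda)=E(f)(\lambda)$, and the constant term of $E(f)(\lambda)$ along $Q\in\mc P$ is
\begin{equation}\label{ct}
\sum_{w\in W(M)}\bigl(J_{Q|wP}\,t(w)f\bigr)_{w\lambda}
\end{equation}
(\cite[IV.1.10 and II.1.7]{MW2}). Choose a nonzero $W$-invariant $q\in\mc O$ such that $\Lambda=q\Lambda_P$ is contained in every $\Lambda_Q$ and $E(f)$ is holomorphic for every $f\in\Lambda$.

For a finitely generated $\mc O$-module $X$, denote by $X^\vee$ the space of $\C$-linear forms on $X$ which vanish on $\mf m^nX$ for some $n$. By the Artin--Rees lemma, $X\mapsto X^\vee$ is exact. The module $\mc D=\mc O^\vee$ is the space of derivatives at $\nu$. It is divisible, and $W$ acts on it by $(wD)(a)=D(a\circ w)$. We obtain an $\mc H$-linear map
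$$\mathbf E:\Lambda\otimes_{\mc O}\mc D\to\mc A(\sigma,\nu)^{\mf F},\qquad f\otimes D\mapsto D(E(f)).$$
By the functional equation, it is invariant under the diagonal action of $W$.

The constant term along $Q\in\mc P$ of a form $\varphi\in\mc A(\sigma,\nu)^{\mf F}$ is a sum of components indexed by the distinct conjugates $w(\sigma_\nu)$. Let $\varphi^Q$ be the component belonging to $\sigma_\nu$. It is a sum of products of a polynomial in $H_Q$ with an element of $\mc A_Q(\sigma_\nu)^{\mf F}$. The map $f\otimes D\mapsto D((J_{Q|P}f)_\lambda)$ identifies $\Lambda_Q\otimes_{\mc O}\mc D$ with the space of such functions.

\begin{lem}\label{onto}
The map $\mathbf E$ is surjective. For $u\in\Lambda\otimes_{\mc O}\mc D$, the component $\mathbf E(u)^Q$ is the image of $\sum_{w\in W}w\cdot u$ in $\Lambda_Q\otimes_{\mc O}\mc D$.
\end{lem}

\begin{proof}
Franke's theorem (\cite[theorem 14 and corollary 1]{F}, see also \cite[section 1]{FS}) states that every automorphic form is a finite sum of Taylor coefficients of cuspidal Eisenstein series, multiplied by scalar functions which make them holomorphic at the point considered. Such a coefficient has its cuspidal support at that point, and the decomposition according to cuspidal support is direct \cite[III.3.2]{MW2}. So $\mc A(\sigma,\nu)^{\mf F}$ is spanned by the coefficients at conjugates of $(M,\sigma_\nu)$. By the functional equations, these have the form $D(E(f))$, with $D\in\mc D$, $f\in\mc V$ and $E(f)$ holomorphic. Choose $a\in\mc O\setminus\{0\}$ with $af\in\Lambda$, and $D'\in\mc D$ with $aD'=D$. Then $D(E(f))=\mathbf E(af\otimes D')$.

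For $f\in\Lambda$, every term of \eqref{ct} is holomorphic at $\nu$, since $J_{Q|wP}t(w)f=t(w)J_{w^{-1}Q|P}f$. The derivatives of the term indexed by $w$ belong to $w(\sigma_\nu)$. Hence only the $w\in W$ contribute to $\mathbf E(f\otimes D)^Q$. The term indexed by $w\in W$ is $(J_{Q|P}(w\cdot f))_{w\lambda}$, and $D$ takes it to the function represented by $w\cdot f\otimes wD$.
\end{proof}

Write $\Lambda_Q^*=\Hom_{\mc O}(\Lambda_Q,\mc O)$ for the dual lattice in the dual space of $\mc V$.

\begin{prop}\label{lattice}
Put $\mc N=\sum_{Q\in\mc P}\Lambda_Q^*\big/\sum_{Q\in\mc P'}\Lambda_Q^*$. There is an isomorphism of $\mc H$-modules
$$\mc A^2(\sigma,\nu)^{\mf F}\simeq(\mc N^\vee)^W.$$
\end{prop}

\begin{proof}
Every cuspidal component of a constant term of $\varphi\in\mc A(\sigma,\nu)^{\mf F}$ is a left translate of some $\varphi^Q$ by an element of $G(F)$. Therefore $\varphi=0$ if and only if $\varphi^Q=0$ for all $Q\in\mc P$ \cite[I.3.4]{MW2}. By Langlands' criterion \cite[I.4.11]{MW2}, $\varphi$ is square integrable if and only if, whenever $\varphi^Q\neq0$, the exponent $\nu$ is a linear combination of the simple roots of $Q$ with strictly negative coefficients. This condition on $Q$ says that $Q\notin\mc P'$. So $\varphi$ is square integrable if and only if $\varphi^Q=0$ for all $Q\in\mc P'$.

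Since our lattices are free, $\Lambda\otimes_{\mc O}\mc D=(\Lambda^*)^\vee$ and $\Lambda_Q\otimes_{\mc O}\mc D=(\Lambda_Q^*)^\vee$. The natural map between these spaces is the restriction of linear forms from $\Lambda^*$ to its submodule $\Lambda_Q^*$. As $\mathbf E$ is surjective and $W$-invariant, it is surjective on the $W$-invariant elements $u$. For these, lemma \ref{onto} gives
$$\mathbf E(u)^Q=|W|\,u|_{\Lambda_Q^*}.$$
Thus $\mathbf E(u)$ is square integrable exactly when $u$ vanishes on $\sum_{Q\in\mc P'}\Lambda_Q^*$, and it is zero exactly when $u$ vanishes on $\sum_{Q\in\mc P}\Lambda_Q^*$. The exactness of $X\mapsto(X^\vee)^W$ finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Choose $\mf F$, $\eta$ and $\varepsilon$ as in section 2. The projector $\varepsilon$ acts on $\mc V$, preserves every $\Lambda_Q$, and commutes with $W$. The scalar in \eqref{norm} is the product of $f_Q$ with a unit of $\mc O$. Proposition \ref{invert} therefore gives
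\begin{equation}\label{scalar}
\varepsilon\Lambda_Q=f_Q^{-1}\,\varepsilon\Lambda_P\ne0.
\end{equation}

This relation implies the properties of the $n_\alpha$ announced in the introduction. They do not depend on the normalization, because the lattices $\varepsilon\Lambda_Q$ do not. If $\langle\nu,\alpha^\vee\rangle=0$, there is a $Q$ with $\nu\in C_Q$ and $\alpha\notin\Sigma(Q)$, and then $n_\alpha=0$ by \eqref{wall}. It follows that $f_{w\ol P}=f_{\ol P}$ for $w\in W$. Since $w\cdot\Lambda_{\ol P}=\Lambda_{w\ol P}$, the divisor of $f_{\ol P}$ is $W$-invariant. Hence $n_{w\alpha}=n_\alpha$ if $\langle\nu,\alpha^\vee\rangle>0$, and $w(f_Q)=f_{wQ}$ for all $Q$.

The composition factors of $\Lambda\otimes_{\mc O}\mc D$ belong to $\Omega$, and $\varepsilon$ acts on this module as the projector onto the generalized $1$-eigenspace of $\eta$. As $\mc A^2(\sigma,\nu)$ is semisimple, proposition \ref{lattice} shows that the multiplicity of $\pi$ is the dimension of $(({}^t\varepsilon\mc N)^\vee)^W$.

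By the choice of $\eta$, the representation of $W$ on $\varepsilon\Lambda_P/\mf m\varepsilon\Lambda_P$ is $Y(\pi)$. A $W$-equivariant linear section of the map onto this quotient gives an equivariant isomorphism $\varepsilon\Lambda_P\simeq\mc O\otimes Y(\pi)$. By \eqref{scalar}, $(\varepsilon\Lambda_Q)^*=f_Q(\varepsilon\Lambda_P)^*$. Since $\mc O$ is flat over $\mc S$, we get
$${}^t\varepsilon\mc N\simeq\bigl(\mc O\otimes_{\mc S}\mc R(\sigma,\nu)\bigr)\otimes_\C Y(\pi)^*.$$
Now $(\mc O\otimes_{\mc S}\mc R(\sigma,\nu))^\vee$ is the graded dual of $\mc R(\sigma,\nu)$. Taking $W$-invariants degree by degree, we obtain the dimension of $\Hom_W(Y(\pi),\mc R(\sigma,\nu))$.
\end{proof}

\begin{proof}[Proof of corollary \ref{sph}]
Normalize by the Gindikin--Karpelevich factors at all places. Then $c_\alpha$ is the stated quotient, up to a nowhere vanishing holomorphic factor. The operators $N_{\ol B_v|B_v}$ preserve the spherical vectors. So, by (N2), the $K$-spherical composition factor $\pi$ of $i_P^G\sigma_\nu$ is a Langlands constituent. By lemma \ref{onto} it is the only spherical composition factor of $\mc A(\sigma,\nu)$, and $Y(\pi)=\mc A_P(\sigma_\nu)^K$.
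\end{proof}

\section{The formula for root systems}

We first simplify $\mc R(\sigma,\nu)$ when none of the $c_\alpha$ vanishes at $\nu$. Let $\mc Y$ be the set of nonzero $y\in\mf a^*$ with $(\nu,y)\ge0$.

\begin{lem}\label{nozero}
Suppose that $n_\alpha\ge0$ for all $\alpha\in\Sigma(P)$. Then $\mc R(\sigma,\nu)$ is isomorphic, as a representation of $W$, to the quotient of $\mc S$ by the ideal generated by the polynomials
$$p_y=\prod_{\alpha\in\Sigma(P),\ \langle y,\alpha^\vee\rangle>0}x_\alpha^{n_\alpha},\qquad y\in\mc Y.$$
\end{lem}

\begin{proof}
Multiply by the $W$-invariant polynomial $d=\prod_{\alpha\in\Sigma(P)}x_\alpha^{n_\alpha}$. One has
$$df_Q=\prod_{\alpha\in\Sigma(P)\cap\Sigma(Q)}x_\alpha^{n_\alpha},$$
and in particular $df_{\ol P}=1$. If $y\in\mc Y\cap C_Q$, then $p_y$ divides $df_Q$. Conversely, given $y\in\mc Y$, choose $Q$ such that $y-t\nu\in C_Q$ for all small $t>0$. Then $y\in C_Q$, so that $Q\in\mc P'$. Since $n_\alpha>0$ implies $\langle\nu,\alpha^\vee\rangle>0$, we have $df_Q=p_y$.
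\end{proof}

\begin{cor}
Suppose that $W$ is trivial and that $n_\alpha\ge0$ for all $\alpha\in\Sigma(P)$. A Langlands constituent of $\sigma_\nu$ occurs in $\mc A^2(\sigma,\nu)$ if and only if $\nu$ is an interior point in $\mf a^*$ of the cone spanned by the roots $\alpha$ with $n_\alpha>0$.
\end{cor}

\begin{proof}
The quotient in lemma \ref{nozero} is nonzero if and only if no $p_y$ is constant. This means that $(\nu,y)<0$ for every $y\ne0$ such that $(y,\alpha)\le0$ for all $\alpha$ with $n_\alpha>0$.
\end{proof}

In the rest of this section, $H$ is a connected complex reductive group with a maximal torus $T$ such that $X_*(T)\otimes\mathbb R=\mf a^*$, and the scalar product is invariant under its Weyl group. Let $\Phi\subset\mf a$ be the root system of $H$. Write $\mf h_j$ for the $j$-eigenspace of $\operatorname{ad}\nu$ on $\mf h$, and $\Phi_j$ for the set of roots in $\mf h_j$. Let $H_0$ be the connected subgroup with Lie algebra $\mf h_0$, and $W_0$ its Weyl group. For $\gamma\in\mf a$, put $x_\gamma(\lambda)=\langle\lambda-\nu,\gamma\rangle$. Let $\mc I\subset\mc S$ be the ideal generated by the polynomials
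$$p_y=\prod_{\gamma\in\Phi_1,\ \langle y,\gamma\rangle>0}x_\gamma,\qquad y\in\mc Y,$$
and let $\Delta$ be the product of the $x_\gamma$ over a positive system of $\Phi_0$. Finally, put
$$E_y=\bigoplus_{\gamma\in\Phi_1,\ \langle y,\gamma\rangle\le0}\mf h_\gamma,\qquad \mc U=\mf h_1\setminus\bigcup_{y\in\mc Y}H_0\cdot E_y.$$

\begin{lem}\label{stable}
If $\nu$ is distinguished for $H$, then $\mc U$ is a single $H_0$-orbit with finite stabilizers. Otherwise $\mc U$ is empty.
\end{lem}

\begin{proof}
Let $e\in\mc U$. By the graded Jacobson--Morozov theorem, $e$ belongs to an $\mf{sl}_2$-triple $(e,h,e')$ with $h\in\mf h_0$ and $e'\in\mf h_{-1}$; we take the zero triple if $e=0$. The centralizer of the triple in $H_0$ is reductive, and its Lie algebra $\mf c$ contains $\nu-h/2$. If $\mf c\ne0$, this centralizer has a nontrivial cocharacter $y$. After conjugation by $H_0$ and possibly a change of sign, $y\in\mc Y$. As $y$ centralizes $e$, we get $e\in E_y$, a contradiction. So $\mf c=0$ and $h=2\nu$. The centralizer of the triple in $\mf h$ is then contained in $\mf h_0$, hence is zero. Thus $\nu$ is distinguished. Moreover $\operatorname{ad}e:\mf h_0\to\mf h_1$ is bijective, so $e$ has a finite stabilizer and lies in the unique open orbit.

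Conversely, let $(e,2\nu,e')$ be a triple with zero centralizer in the semisimple Lie algebra $\mf h$. The $H_0$-conjugates of $e$ belong to triples of the same kind. So, to prove that $e\in\mc U$, it is enough to show that $e\in E_y$ and $y\neq0$ imply $(\nu,y)<0$. We may treat the simple factors separately, and so assume that the scalar product is the Killing form.

For $j>0$, consider the polynomial $F_j(z)=\det((\operatorname{ad}z)^{2j}:\mf h_{-j}\to\mf h_j)$ on $\mf h_1$, formed with respect to fixed bases. It does not vanish at $e$, and
$$F_j(\exp(t\operatorname{ad}y)e)=\exp(2t\kappa_j)F_j(e),\qquad\kappa_j=\sum_{\gamma\in\Phi_j}\langle y,\gamma\rangle.$$
Since $e\in E_y$, the element $\exp(t\operatorname{ad}y)e$ tends, as $t\to+\infty$, to a limit $e_0$ which commutes with $y$. Hence $\kappa_j\le0$ for all $j>0$, and $(\nu,y)=2\sum_{j>0}j\kappa_j\le0$. In case of equality, $F_1(e_0)=F_1(e)\ne0$. Then $\operatorname{ad}e_0:\mf h_0\to\mf h_1$ is surjective. As both spaces have the same dimension, it is injective, and $y=0$.
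\end{proof}

\begin{prop}\label{sign}
The subspace of $\mc S/\mc I$ on which $W_0$ acts by the sign character is spanned by the class of $\Delta$. It is nonzero if and only if $\nu$ is distinguished for $H$.
\end{prop}

\begin{proof}
Put $\partial(a)=\Delta^{-1}\sum_{w\in W_0}\operatorname{sgn}(w)w(a)$. The sign components of $\mc S$ and $\mc I$ are $\Delta\mc S^{W_0}$ and $\Delta\partial(\mc I)$. So we have to compute $\mc S^{W_0}/\partial(\mc I)$.

We use equivariant Chow groups $A_{H_0}$ with complex coefficients (\cite{EG}, \cite{Br}), identifying $x_\gamma$ with the first Chern class of $\gamma$. Then $A_{H_0}(\mf h_1)=\mc S^{W_0}$. For $y\in\mc Y$, choose a Borel subgroup $B_y\supset T$ of $H_0$ whose roots are nonpositive on $y$. It stabilizes $E_y$, and the map
$$H_0\times^{B_y}E_y\longrightarrow\mf h_1$$
is proper with image $H_0\cdot E_y$. The equivariant Chow group of its source is $\mc S$. Since $p_y$ is the Euler class of $\mf h_1/E_y$, the localization formula on $H_0/B_y$ shows that the direct image is $a\mapsto\pm\partial(p_ya)$.

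There are only finitely many distinct subspaces $E_y$, so $\mf h_1\setminus\mc U$ is closed. A proper surjective morphism is surjective on Chow groups with complex coefficients. Hence $\partial(\mc I)$ is the image of $A_{H_0}(\mf h_1\setminus\mc U)$ in $A_{H_0}(\mf h_1)$, and the excision sequence gives
$$\mc S^{W_0}/\partial(\mc I)\simeq A_{H_0}(\mc U).$$
If $\nu$ is not distinguished, this is zero by lemma \ref{stable}. If $\nu$ is distinguished, then $\mc U=H_0/\Gamma$ with $\Gamma$ finite, and $A_{H_0}(\mc U)=A_\Gamma(\mathrm{pt})=\C$ is spanned by $1$.
\end{proof}

\section{The formula in the generic case}

In this section $G$ is split and semisimple, and $\sigma$ is globally generic and everywhere tempered, with a parameter $\mc L$. By (P1), section 4 applies to $H$ and $T=Z(\wh M)^\circ$. By (P2), $L^S(s,\sigma,r_\gamma)$ has a simple pole at $s=1$ if $\gamma\in\Phi$, and is finite and nonzero there otherwise. Since $L^S(s,w\sigma,r_{w\gamma})=L^S(s,\sigma,r_\gamma)$, the group $W$ permutes $\Phi_0$ and $\Phi_1$. It therefore acts on $\Delta$ by a character $\chi:W\to\{\pm1\}$. By (P3), $W_0\subset W$, and the restriction of $\chi$ to $W_0$ is the sign character.

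Let $P_\nu=M_\nu U_\nu\supset P$ be the parabolic subgroup whose Levi factor is generated by $M$ and the roots orthogonal to $\nu$. Choose a global Whittaker datum for $M_\nu$ which induces on $M$ a datum for which $\sigma$ is globally generic. For every $v$, the unitary representation $i_{P\cap M_\nu}^{M_\nu}\sigma_v$ has, up to a scalar, exactly one Whittaker functional (continuous if $v$ is archimedean). It is given by the Jacquet integral, which is entire in the inducing parameter and nonzero at every point \cite[chapter 3]{Sh}. So this representation has a unique generic irreducible summand $\theta_v$, and $\theta_v$ occurs once. For almost all $v$ it is spherical \cite{CS}. Put $\theta=\otimes_v\theta_v$. We define $\pi(\sigma,\nu)$ as the tensor product of the Langlands quotients of the $i_{P_\nu}^G\theta_{v,\nu}$.

\begin{lem}\label{char}
The representation $Y(\pi(\sigma,\nu))$ contains $\chi$. Its dimension is the multiplicity of $\sigma$ in the cuspidal spectrum of $M$.
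\end{lem}

\begin{proof}
Let $X$ be the analog of $\mc A_P(\sigma)$ for $M_\nu$ and $P\cap M_\nu$. It is a direct sum of irreducible representations with tempered components. The elements of $W$ fix $\nu$, so they are represented in $M_\nu(F)$. One has $\mc A_P(\sigma_\nu)=i_{P_\nu}^GX_\nu$, and the action of $w\in W$ is induced from the value at $\lambda=0$ of the standard operator $J(w,\lambda)$ on $X$. By (N2), for an irreducible summand $\theta'$ of $X$, the representation $\pi(\sigma,\nu)$ occurs in $i_{P_\nu}^G\theta'_\nu$ once if $\theta'\simeq\theta$, and not at all otherwise. Hence
$$Y(\pi(\sigma,\nu))\simeq\Hom_{M_\nu(\A)}(\theta,X),$$
which proves the second assertion.

For $\phi\in X$, consider the Whittaker coefficient at $1$ of the Eisenstein series on $M_\nu$ formed with $\phi_\lambda$. For factorizable $\phi$ and $S$ large enough, it is the product of the Jacquet integrals at the places in $S$ with
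$$\prod_\gamma L^S(1+\langle\lambda,\gamma\rangle,\sigma,r_\gamma)^{-1},$$
where $\gamma$ runs over the weights which are positive for $P$ and vanish on $\nu$ (\cite{CS}, \cite[chapter 7]{Sh}). By (P2), the coefficient is thus of the form $\Delta(\lambda)\mc W(\phi,\lambda)$, where $\mc W(\phi,\lambda)$ is holomorphic at $0$ and $\mc W(\cdot,0)$ is a nonzero Whittaker functional on $X$. The functional equation of the Eisenstein series gives
$$\Delta(w\lambda)\,\mc W(J(w,\lambda)\phi,w\lambda)=\Delta(\lambda)\,\mc W(\phi,\lambda)\qquad(w\in W).$$
Therefore $\mc W(J(w,0)\phi,0)=\chi(w)\mc W(\phi,0)$. It follows that $\mc W(\cdot,0)$ does not vanish on the $\chi$-isotypic part of $X$. This part then has a generic irreducible summand, which can only be $\theta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{gen}]
Let $\alpha\in\Sigma(P)$ with $\langle\nu,\alpha^\vee\rangle>0$. As $\sigma$ is tempered, the local factors of $c_\alpha$ are finite and nonzero at $\nu$. So $n_\alpha$ is the order of the pole of
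$$\prod_{\gamma\in\mathbb R_{>0}\alpha^\vee}\frac{L^S(\langle\lambda,\gamma\rangle,\sigma,r_\gamma)}{L^S(1+\langle\lambda,\gamma\rangle,\sigma,r_\gamma)}.$$
The Euler products converge absolutely for $\operatorname{Re}s>1$. Consequently
\begin{equation}\label{orders}
n_\alpha=-\sum_{\gamma\in\mathbb R_{>0}\alpha^\vee,\ \langle\nu,\gamma\rangle\le1}\operatorname{ord}_{s=\langle\nu,\gamma\rangle}L^S(s,\sigma,r_\gamma).
\end{equation}
Under the assumption of the theorem, this is $1$ if the ray $\mathbb R_{>0}\alpha^\vee$ meets $\Phi_1$, and $0$ otherwise. By lemma \ref{nozero}, $\mc R(\sigma,\nu)\simeq\mc S/\mc I$.

If $\nu$ is distinguished, the class of $\Delta$ is nonzero by proposition \ref{sign}, and it spans a copy of $\chi$. Lemma \ref{char} and theorem \ref{main} give (i). In the situation of (ii), $Y(\pi(\sigma,\nu))=\chi$. As $\chi$ restricts to the sign character of $W_0$, proposition \ref{sign} shows that the $\chi$-isotypic part of $\mc S/\mc I$ is spanned by the class of $\Delta$, and that it is nonzero exactly for distinguished $\nu$.
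\end{proof}

\section{Residual representations attached to modular forms}

Let $F=\mathbb Q$, let $G$ be split and adjoint, and let $M$ be of type $A_{m_1}\times\dots\times A_{m_l}$. The center of $M$ is a split torus, and the quotient of $M$ by it is $\prod_iPGL_{m_i+1}$. Let $f$ be a holomorphic cuspidal newform of weight at least $2$, with trivial character and without complex multiplication. By the theorem of Newton and Thorne \cite{NT}, for every $m\ge1$ the symmetric power $\Sym^mf$ exists as a cuspidal representation of $PGL_{m+1}(\A)$. It is everywhere tempered, because the representation attached to $f$ is.

Let $\sigma$ be the pullback to $M(\A)$ of $\boxtimes_i\Sym^{m_i}f$. It is globally generic, has multiplicity one, and is determined by its Satake parameters. These lie in the image $\mc L$ of the principal homomorphism $SL_2(\C)\to\wh M$.

The group $\mc L$ is a parameter for $\sigma$. Indeed, its centralizer in $\wh M$ is the center, which gives (P1). Each $L^S(s,\sigma,r_\gamma)$ is a product of functions $L^S(s,\Sym^jf)$. For $j\ge1$ these are finite and nonzero at $s=1$ \cite{JS}, which gives (P2). The Weyl group of $H$ is represented by elements which centralize $\mc L$. It therefore fixes the Satake parameters, which gives (P3).

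\begin{prop}\label{lift}
Let $\nu$ be distinguished for $H$, and decompose $\wh{\mf g}$ under the product of $\mc L$ with the $SL_2(\C)$ belonging to $2\nu$. Suppose that $L(1/2,\Sym^jf)\ne0$ for every $j$ such that $\Sym^j\boxtimes\Sym^k$ occurs in $\wh{\mf g}$ with $k$ odd. Then $\pi(\sigma,\nu)$ occurs in $\mc A^2(\sigma,\nu)$ with multiplicity one. If the center of $H$ has odd order, the condition is empty.
\end{prop}

\begin{proof}
The numbers $\langle\nu,\gamma\rangle$ lie in $\frac12\mathbb Z$, and the value $1/2$ occurs only in summands with $k$ odd. So theorem \ref{gen} applies. Distinguished nilpotent orbits are even \cite[5.7]{C}, so the element $\exp(2\pi i\nu)$, of order at most $2$, is central in $H$. If it is trivial, no odd $k$ occurs.
\end{proof}

We finish with some cases in exceptional groups.

\medskip\noindent$\mathbf{E_8}$: The types of $H$ and the numbers of distinguished orbits are taken from \cite[13.1]{C}.
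\begin{enumerate}
\item $M$ is of type $A_1$ and $H$ of type $E_7$. Here $\wh{\mf g}=\Sym^2\oplus\mf h\oplus(\Sym^1\boxtimes\C^{56})$. Each of the six distinguished orbits gives a residual representation if $L(1/2,f)\ne0$.
\item $M$ is of type $A_2$ and $H$ of type $E_6$. Each of the three distinguished orbits gives a residual representation, for every $f$.
\item $M$ is of type $A_2\times A_2$ and $H$ of type $G_2\times G_2$. Each distinguished orbit gives a residual representation, for every $f$.
\item $M$ and $H$ are both of type $A_4$. The regular orbit gives a residual representation, for every $f$.
\end{enumerate}

\medskip\noindent$\mathbf{F_4}$: Under its subgroup of type $G_2\times A_1$, the Lie algebra of $\wh G$ decomposes as $\mf g_2\oplus\mf{sl}_2\oplus(\C^7\boxtimes\Sym^4)$. Take for $\mc L$ the $SL_2(\C)$ of a short root of $G_2$. Write $[i,j,k]$ for the representation $\Sym^i\boxtimes\Sym^j\boxtimes\Sym^k$ of the product of $\mc L$, of its centralizer in $G_2$, and of the factor $A_1$. Then
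$$\wh{\mf g}=[2,0,0]\oplus[0,2,0]\oplus[0,0,2]\oplus[3,1,0]\oplus[1,1,4]\oplus[2,0,4].$$
So $H$ is of type $A_1\times A_1$. The zero weight space of a maximal torus $T$ of $H$ is $\mathrm{Lie}(T)\oplus\Sym^2\oplus\Sym^2$. Hence the centralizer $\wh M$ of $T$ is of type $A_1\times A_1$, with $\mc L$ principal in it, and we are in the situation above. Let $a$ and $b$ be the positive roots of the two factors of $H$, and define the distinguished point $\nu$ by $\langle\nu,a\rangle=\langle\nu,b\rangle=1$. Proposition \ref{lift} would require both $L(1/2,f)$ and $L(1/2,\Sym^3f)$ to be nonzero. Theorem \ref{main} gives the exact condition.

\begin{prop}\label{F4}
For these data, the multiplicity of $\pi(\sigma,\nu)$ in $\mc A^2(\sigma,\nu)$ is $1$ if $L(1/2,\Sym^3f)\ne0$, and $0$ otherwise. It does not depend on the order of vanishing of $L(s,f)$ at $s=1/2$.
\end{prop}

\begin{proof}
No nonzero weight of $T$ vanishes on $\nu$. So $W$ is trivial and $Y(\pi(\sigma,\nu))$ is a line. The weights $\gamma$ with $0<\langle\nu,\gamma\rangle\le1$ are $a$, $b$, $a/2$ and $b-a/2$. The restrictions of the corresponding $r_\gamma$ to $\mc L$ are $1$, $1\oplus\Sym^2$, $\Sym^1\oplus\Sym^3$ and $\Sym^1$. Let $k_j$ be the order of $L(s,\Sym^jf)$ at $s=1/2$, and put $k=k_1+k_3$. Formula \eqref{orders} used only temperedness. It shows that the integers $n_\alpha$ on the rays of $a$, $b$ and $b-a/2$ are $1-k$, $1$ and $-k_1$, and that the others vanish.

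Put $x=x_a$, $z=x_b$ and $u=z-x/2$. Up to a constant, $f_Q$ depends only on the signs of $a$, $b$ and $b-a/2$ on the interior of $C_Q$:
$$\begin{array}{c|cccccc}
\text{signs}&{+}{+}{+}&{+}{+}{-}&{+}{-}{-}&{-}{+}{+}&{-}{-}{+}&{-}{-}{-}\\ \hline
f_Q&1&u^{k_1}&z^{-1}u^{k_1}&x^{k-1}&x^{k-1}z^{-1}&x^{k-1}z^{-1}u^{k_1}
\end{array}$$
The number $(\nu,y)$ is a linear combination of $\langle y,a\rangle$ and $\langle y,b\rangle$ with positive coefficients. Hence each of the first four sectors contains a chamber belonging to $\mc P'$, and the last two contain none. Since $z^{-1}u^{k_1}\equiv z^{-1}(-x/2)^{k_1}$ modulo $\mc S$, we find
$$\sum_{Q\in\mc P'}\mc Sf_Q=\mc S+\mc Sx^{k-1}+\mc Sx^{k_1}z^{-1},$$
and $\mc R(\sigma,\nu)$ is generated by the class of $x^{k-1}z^{-1}$. If $k_3\ge1$, this class is zero. If $k_3=0$, the monomial $x^{k_1-1}z^{-1}$ is not a multiple of any of the three monomial generators above, whereas its products with $x$ and with $z$ are. So $\mc R(\sigma,\nu)$ has dimension one, and theorem \ref{main} applies.
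\end{proof}

\end{document}
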